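\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{quest}[thm]{Question}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}

\title{Monodromy of nodal curves and their branches on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A generic K3 surface of genus $g$ over $\CC$ carries $N_g$ rational curves in its primitive linear system. Each curve has $g$ nodes, and each node has two branches. For every $g\geq 2$ we determine the monodromy group of these $2gN_g$ branches. It is the full iterated wreath product if $\sum_{k\geq1}N_{g-k^2}$ is odd, and an explicit subgroup of index two otherwise. On a fixed generic K3 surface, we show that the corresponding group for the curves of genus $h$ through $h$ moving points has index at most two in the wreath product, for all $1\leq h<g$.
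\end{abstract}
\maketitle

\section{Introduction}

The solutions of an enumerative problem are permuted when its data vary, and the resulting group detects any hidden structure on them. Harris \cite{Ha79} computed this group for flexes, for bitangents and for lines on hypersurfaces, and found the symmetric group except in low degree. Later work is surveyed in \cite{SY21}.

Let $(X,L)$ be a generic primitively polarized K3 surface of genus $g\geq2$ over $\CC$. The rational curves in $|L|$ are nodal \cite{Ch02}, and their number $N_g$ is given by the Yau--Zaslow formula \cite{YZ96,Be99}
\[
\sum_{g\geq0}N_gq^g=\prod_{n\geq1}(1-q^n)^{-24}.
\]
Ciliberto and Dedieu \cite{CD12} proved that the monodromy is transitive on these curves for $3\leq g\leq 11$, $g\neq10$. In \cite{CD14} they asked whether it is always the symmetric group. Zhan \cite{Zh22} proved this for $g\leq3$, and Saini \cite{Sa20} for $g=3,4$. In positive genus, Bruno and Lelli-Chiesa \cite{BLC21} proved that the curves of geometric genus $h\geq4$ in $|L|$ form an irreducible family.

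We study a finer group, which also records what happens to the singular points. Let $B_d=(\ZZ/2\ZZ)\wr S_d$ be the group of symmetries of $d$ nodes with their branches. The monodromy of the branches of $N$ curves with $d$ nodes each lies in $B_d\wr S_N$. This group has the character
\[
\chi=(\text{sign on the $N$ curves})\cdot(\text{sign on the $2dN$ branches}).
\]
Let $U_g$ be a small enough Zariski open subset of the Hilbert scheme of primitive K3 surfaces in $\PP^g$, or of the space of ternary sextic forms if $g=2$. Let $G_g\subset B_g\wr S_{N_g}$ be the image of $\pi_1(U_g)$. Put
\[
e_g=N_{g-1}+N_{g-4}+N_{g-9}+\cdots,
\]
where $N_0=1$ and terms with negative index are zero.

\begin{theorem}\label{main}
Let $g\geq2$. If $e_g$ is odd, then $G_g=B_g\wr S_{N_g}$. If $e_g$ is even, then $G_g=\ker\chi$.
\end{theorem}

For $g\leq20$ the first case occurs exactly for $g=4,12,16,20$. So there is a hidden relation already for double planes and quartics. If we forget the branches, the group becomes $S_g\wr S_{N_g}$ for every $g$. If we also forget the nodes, it becomes $S_{N_g}$.

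The relation comes from the determinant of cohomology in Beauville's proof of the Yau--Zaslow formula. This invariant was brought into that proof by Pajwani and P\'al \cite{PP22}. See \S2. The cases $g=2,3$ are treated in \S3. For $g\geq4$ we degenerate $X$ to a union of two scrolls, as in \cite{CLM93,Ch99}. We describe a small cluster of rational curves explicitly, by a rescaling in the spirit of \cite{CH98}. We then move every other rational curve through a sequence of walls until its limit is a nodal chain. The idea of following a component through walls is borrowed from \cite{CHT23}. See \S\S4--6.

The action on branches also lets us treat positive genus on a fixed surface. The number $N_{g,h}$ of curves of geometric genus $h$ in $|L|$ through $h$ generic points was found by Bryan and Leung \cite{BL00}.

\begin{theorem}\label{positive}
Fix a generic $(X,L)$ of genus $g\geq2$, and let $1\leq h<g$. As the $h$ points move in $X$, the monodromy group of the branches of the genus $h$ curves through them contains $\ker\chi\subset B_{g-h}\wr S_{N_{g,h}}$. In particular, it acts on the curves as the full symmetric group.
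\end{theorem}

See \S7. Theorem \ref{main} also sharpens the arithmetic corollaries of \cite{Zh22}.

\begin{cor}\label{arith}
Let $F$ be a number field and $g\in\{2,3\}$. For a Zariski-dense set of sextic forms (if $g=2$) or quartic surfaces (if $g=3$) over $F$, the Galois group of the $2gN_g$ branches contains $\ker\chi$.
\end{cor}

We do not decide whether the index in Theorem \ref{positive} is one or two. Our method needs the class to be primitive, and it leaves the following question open.

\begin{quest}
Let $g\geq3$ and $k\geq2$. Is the monodromy group of the integral rational curves in $|kL|$ the full symmetric group?
\end{quest}

\section{Wreath products and the sign character}

A \emph{flip} in $B_d$ exchanges the two branches of one node. A \emph{swap} is an element of order two which exchanges two nodes. Both fix all other branches. An element of $B_d\wr S_N$ is \emph{cuspidal} if it exchanges two curves, acts trivially on the others, and its square is a flip on each of the two. It is \emph{tacnodal} if it acts as a swap on an odd number of curves, fewer than $N$, and trivially on the others.

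\begin{lemma}\label{group}
Let $G\subset B_d\wr S_N$ with $N\geq4$. Suppose that $G$ maps onto $S_N$, and that the stabilizer of a curve maps onto $B_d$. Suppose that $G$ contains a cuspidal element and, if $d\geq2$, a tacnodal element $\tau$. Then $G\supset\ker\chi$.
\end{lemma}

\begin{proof}
By conjugation, $G$ contains a cuspidal element $\sigma_{ab}$ for each pair of curves $a,b$. Let $K_{ab}\subset G\cap B_d^N$ consist of the elements supported on $\{a,b\}$ whose two components agree in the abelianization $B_d^{\rm ab}$. These subgroups are all conjugate. The group $K_{ab}$ contains $\sigma_{ab}^2$. It contains $[\tau,\sigma_{ab}]$ if $a$ is in the support of $\tau$ and $b$ is not.

The stabilizer of both $a$ and $b$ still acts on $a$ as $B_d$, because we can correct an element by some $\sigma_{bc}$. So the projection of $K_{ab}$ to the factor $a$ is normal. It contains a flip, and a swap if $d\geq2$, so it is $B_d$. Then $[K_{ab},K_{ac}]$ is the commutator subgroup of that factor. Hence $G$ contains the kernel of the product map $B_d^N\to B_d^{\rm ab}$. The quotient of $B_d\wr S_N$ by this kernel is $B_d^{\rm ab}\times S_N$. There $\tau$ and the $\sigma_{ab}$ generate the kernel of $\chi$.
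\end{proof}

\begin{prop}\label{sign}
On $\pi_1(U_g)$ we have $\chi=(\det H^2(X))^{e_g}$. In particular, $G_g\subset\ker\chi$ if and only if $e_g$ is even.
\end{prop}

\begin{proof}
We shrink $U_g$ freely. Given a family of varieties $Z\to U_g$ and a virtual real local system $\mathcal F$ on $Z$, let $d(Z,\mathcal F)$ be the sign of the determinant of the monodromy on $\sum(-1)^iH^i_c(Z_u,\mathcal F)$. It is multiplicative over strata. Write $d(Z)$ when $\mathcal F=\mathbb R$.

We claim that $d(Z,\mathcal F)=1$ if $\mathcal F$ has rank zero and trivial determinant. After stratifying, $Z$ is the interior of a smooth bundle of compact manifolds with boundary. Restrict this bundle to a loop. By the index theorem of \cite{DWW03}, the class in $KO(S^1)$ of the fiberwise homology of $\mathcal F$ is the Becker--Gottlieb transfer of $[\mathcal F]$. The transfer is a stable map from $S^1_+$, so it factors through the $1$-skeleton, where $[\mathcal F]=0$. Poincar\'e duality gives the claim.

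Let $J\to|L|$ be the compactified Jacobian of degree $g$. Suppose that $C\in|L|$ has normalization $\nu\colon\tilde C\to C$ of positive genus. Pulling back sheaves by $\nu$, modulo torsion, fibers each stratum of $J_C$ over a torsor under $\operatorname{Pic}^0\tilde C$. These fibrations are equivariant for $\operatorname{Pic}^0C\to\operatorname{Pic}^0\tilde C$, whose kernel is connected. So the cohomology of their fibers is constant along the torsor. Thus, over suitable strata of the family of linear systems, the virtual cohomology of $J_C$ is a tensor multiple of $\sum(-1)^i\Lambda^iH^1(\tilde C)$. It has rank zero and trivial determinant, and contributes nothing to $d(J)$.

If $C$ is rational, then $J_C$ is a union of torsors under tori, one for each set $I$ of nodes. Its virtual cohomology is $\sum_I\sum_i(-1)^i\Lambda^i\mathbb R^I$, where $B_g$ acts by signed permutations. This has rank $1$. A flip has trace $3$ and a swap has trace $1$, so the determinant is the sign on branches. Summing over the $N_g$ curves gives $d(J)=\chi$.

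The varieties $J$ and $X^{[g]}$ are smooth and projective with trivial canonical bundle, and they are birational over $\CC(U_g)$ \cite{Be99}. By Kontsevich's theorem they have the same class in the completed Grothendieck ring of varieties over this field \cite{DL99}. Taking cohomology graded by weight, we get $d(J)=d(X^{[g]})$.

Finally, $H^*(X^{[g]})$ is the coefficient of $q^g$ in $\operatorname{Sym}(\bigoplus_{n\geq1}H^*(X)q^n)$ \cite{GS93}. Its determinant is therefore a power of $\det H^*(X)=\det H^2(X)$. The traces of a reflection have generating function
\[
\prod_{n\geq1}(1-q^n)^{-23}(1+q^n)^{-1}=\sum_{g\geq0} N_gq^g\cdot\sum_{k\in\ZZ}(-1)^kq^{k^2}.
\]
So the eigenvalue $-1$ has multiplicity congruent to $e_g$ modulo $2$. This proves the formula. The last assertion follows because a loop around a one-nodal surface acts on $H^2(X)$ as a reflection.
\end{proof}

\section{Double planes and quartic surfaces}

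Let $W$ be the closure of the variety of pairs $(X,C)$ with $X\in U_g$ and $C\in|L|$ rational. Its projection is \'etale at every integral immersed curve on a smooth surface, since the normal bundle of such a curve is $\mathcal O(-2)$.

\begin{lemma}\label{low}
Let $g\in\{2,3\}$. Take a generic surface among those carrying a rational curve with one cusp, or with one tacnode, and otherwise nodes. Then all curves in $|L|$ are integral, and all other rational curves in $|L|$ are nodal.
\end{lemma}

\begin{proof}
These surfaces form hypersurfaces in the parameter space. Let $g=2$. The binary sextics giving a non-nodal rational curve or a reducible curve form a $GL_2$-invariant cone of dimension $4$. The sextic forms on a union of two lines form a space of dimension $13$. Those with both restrictions in the cone have dimension at most $7$. Moving the lines, we get codimension at least $13-7-4=2$.

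Let $g=3$. A generic quartic through a given integral plane quartic contains no line or conic. Indeed, the possible lines and conics form families of dimensions $3$ and $6$, and they impose $4$ and $7$ conditions.

The integral non-nodal rational plane quartics form a $GL_3$-invariant cone $\Sigma$ of dimension $11$. For a given member, the lines cutting a divisor of a given projective type form a family of dimension at most one. Only finitely many lines cut a fourfold point. Now restrict $\Sigma$ to a fixed line. It follows that the fibers have dimension at most $6$ over forms with at least three distinct roots. They have dimension at most $7$ over the other forms, which have dimension $3$. So, among the $25$ dimensions of quartic forms on two planes, those with both restrictions in $\Sigma$ have dimension at most $\max(5+12,3+14)=17$. Moving the planes, we get codimension at least $25-17-6=2$.
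\end{proof}

\noindent{\bf Proof of Theorem \ref{main} for $g=2,3$.} The group $G_g$ maps onto $S_{N_g}$ by \cite{Ha79,Zh22}. Restriction of forms to a line or a plane is a linear surjection. So $W$ fibers, with linear fibers, over the family of all rational double covers of lines, or of all rational plane quartics. The nodal ones are the canonical models of $\PP^1$ with $g$ pairs of points identified. Hence the stabilizer of a curve maps onto $B_g$.

This description also shows that $W$ is unibranch with smooth normalization at the curves of Lemma \ref{low}. A loop in $W$ around the cuspidal curves gives a flip, and a loop around the tacnodal curves gives a swap. A cuspidal curve counts twice \cite{Be99}. By Lemma \ref{low} we obtain a cuspidal and a tacnodal element. Now apply Lemma \ref{group} and Proposition \ref{sign}. $\square$

\medskip
\noindent{\bf Proof of Corollary \ref{arith}.} The Galois group over $F(U_g)$ contains $G_g$. Apply the Hilbert irreducibility theorem. $\square$

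\section{Unions of two scrolls}

In \S\S4--6 we assume $g\geq4$. Let $E\subset\PP^g$ be an elliptic normal curve, with hyperplane class $L$ of degree $g+1$. Let $f_1\neq f_2$ be classes of degree two on $E$, with double covers $\pi_i\colon E\to\PP^1$ and involutions $\iota_i$. The lines spanned by the fibers of $\pi_i$ are the rulings of a smooth scroll $R_i$. The two scrolls meet transversally along $E$.

By \cite{CLM93}, the union $X_0=R_1\cup R_2$ is a smooth point of the Hilbert scheme, on the component of primitive K3 surfaces. Moreover, the tangent space maps onto $H^0(T^1_{X_0})$, where $T^1_{X_0}=N_{E/R_1}\otimes N_{E/R_2}$ has degree $16$. No genericity is needed here, because the Atiyah extension of $T_{X_0}$ has $H^2=0$. Indeed, $H^2(T_{X_0})$ is dual to a subspace of $\bigoplus H^0(\Omega^1_{R_i})=0$, and regluing by translations of $E$ shows that $H^1(T_{X_0})$ maps onto $H^2(\mathcal O_{X_0})$.

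Blow up the Hilbert scheme along the locus of these unions. Let $\HH_0$ be the open part of the exceptional divisor where the section of $T^1$ has distinct zeros $p_1,\dots,p_{16}$. They are subject only to
\begin{equation}\label{rel}
p_1+\dots+p_{16}\sim 4L-(g-3)(f_1+f_2).
\end{equation}
Let $\HH$ be the union of $\HH_0$ and the locus of smooth surfaces, and let $t$ be a local equation of $\HH_0$. Near a point of $E$ the family of surfaces is
\[
uv=t\varphi(z),\qquad R_1=\{v=0\},\quad R_2=\{u=0\}.
\]
Here $\varphi$ depends also on the point of $\HH$, and it has simple zeros at the $p_j$.

We now take the closure $W$ in $\HH\times\check\PP^g$. A hyperplane section $C$ of $X_0$ is determined by $D=C\cdot E\in|L|$. On $R_i$ it consists of a section $H_i$ and some rulings. The divisor $H_i\cdot E$ is what remains of $D$ after removing as many fibers of $\pi_i$ as possible.

An \emph{arc} is a disc in $W$ whose punctured part lies over $U_g$. If its center lies over $\HH_0$, it gives, after base change, a limit stable map $f\colon\Gamma\to X_0$ of genus zero. A \emph{contact} is a point over $E$ on a non-contracted component of $\Gamma$. It has a side, $R_1$ or $R_2$, and an order of intersection with $E$.

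\begin{lemma}\label{balance}
(1) On a connected component of $f^{-1}(E)$ not lying over a $p_j$, the orders of the contacts on the two sides have the same sum.

(2) A contact of $H_i$ at a smooth point of $\Gamma$ lies over a $p_j$ and has order one.

(3) The map $W\to\HH$ has finite fibers over $\HH_0$.
\end{lemma}

\begin{proof}
(1) The function $u$ has no zeros on the corresponding part of a nearby curve. So its winding numbers along the boundary circles add up to zero. They are the orders of the contacts, with opposite signs on the two sides.

(2) The first assertion follows from (1). Suppose that $H_1$ has order at least two. Then on a nearby disc $u$ has at least two zeros, while $uv=t\varphi$ has only one.

(3) Cut $\Gamma$ at a contact of order $k$ over $z$, and keep the part containing it. Take the divisors cut on $E$ by the components of this part, and add them with signs given by their sides. By (1), $kz$ is equivalent to an integral combination of $L,f_1,f_2$ and the $p_j$. So the fiber is countable, hence finite.
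\end{proof}

Parts (1) and (2) apply equally to limits of components of reducible rational curves on the smooth surfaces. We shrink $\HH$ around $\HH_0$ so that $W\to\HH$ is finite.

Call a point of $\HH_0$ \emph{good} if $f_1-f_2$ is not torsion and none of the classes $2p_j$ and $p_i\pm p_j$ ($i\neq j$) lies in $\ZZ f_1+\ZZ f_2$. Join each $z\in E$ to $\iota_1z$ and $\iota_2z$. At a good point, every orbit of $\langle\iota_1,\iota_2\rangle$ becomes an infinite path. The orbits of the eight fixed points of $\iota_1$ and $\iota_2$ are one-sided, and all others are two-sided. These eight points and the $p_j$ lie in $24$ different orbits. We call them \emph{centers}, and we call the points of their orbits \emph{special}.

\begin{lemma}\label{shape}
Suppose that an arc is centered over a good point, and that $D$ contains a point which is not special. Then
\begin{equation}\label{D}
D=w(x_1+\dots+x_\ell)+D',\qquad x_2=\iota_2x_1,\ x_3=\iota_1x_2,\ \dots,
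\end{equation}
where $\ell$ is odd and $D'$ consists of special points. The path from $H_1$ to $H_2$ in $\Gamma$ has $\ell$ nodes, over $x_1,\dots,x_\ell$. Its inner components are covers of rulings of degree $w$, totally ramified at these nodes.

If $H_i$ passes through a special point $z$, then $\iota_iz$ is farther from the center than $z$. If $z=p_j$, then $H_i$ is transverse to $E$ at $z$. In particular, the multiplicities of $D'$ do not increase as one moves away from a center.
\end{lemma}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be cut off by a node and contain neither $H_1$ nor $H_2$. By stability its image is a nonempty chain of rulings, along one orbit. At an end of this chain, $\Gamma'$ has contacts on one side only. By Lemma \ref{balance}, each end is a $p_j$ or the image of the cutting node. The chain has two ends if the orbit is two-sided, and it has an outer end in any case. So the orbit is special.

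It follows that every contact over a non-special point is a node of the path from $H_1$ to $H_2$. It also follows that nothing hangs from the inner components of this path. Lemma \ref{balance}(1) now gives the first paragraph.

A contact of $H_i$ over a special point $z$ is either a smooth point of $\Gamma$, or a node cutting off some $\Gamma'$. In the first case Lemma \ref{balance}(2) applies. In the second case $z$ is not a $p_j$, and it is the outer end of the chain. The last ruling lies on the side opposite to $H_i$, so $\iota_iz$ is farther out.
\end{proof}

We call $\rho=\ell/w$ the \emph{length} of the divisor \eqref{D}. It is measured by a cross-ratio. Let $o$ be a point over $\HH_0$ of the normalization $\tilde W$. Choose generic points $a,a'\in H_1$ and $b,b'\in H_2$, and extend them to the nearby curves by transversal hypersurfaces. On the normalizations of these curves, put
\[
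\lambda=\frac{(a-a')(b-b')}{(a-b)(a'-b')}.
\]

\begin{lemma}\label{cross}
The function $\lambda$ is holomorphic at $o$. Let $o'$ be a nearby point, over a good point, with divisor \eqref{D}.

(1) The function $\lambda^w/t^\ell$ is a unit at $o'$, with absolute value
\begin{equation}\label{formula}
\left|\gamma\cdot\frac{\varphi(x_1)\cdots\varphi(x_\ell)}{\kappa_1\kappa_2\,\Delta_1\cdots\Delta_{\ell-1}}\right|.
\end{equation}
Here $\kappa_1$ is the leading coefficient of $u|_{H_1}$ at $x_1$, and $\kappa_2$ is that of $v|_{H_2}$ at $x_\ell$, in coordinates from the bases of the rulings. As $o'\to o$, the factors $\gamma^{\pm1}$ and $\Delta_k$ stay bounded, and $\Delta_k\to0$ if $x_k$ and $x_{k+1}$ collide.

(2) As $o'\to o$, the points $\pi_1(x_1)$ and $\pi_2(x_\ell)$ have limits which depend only on $o$.
\end{lemma}

\begin{proof}
The meromorphic function $\lambda$ tends to zero along every arc centered at $o$. It is therefore holomorphic, by normality.

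(1) Take an arc centered at $o'$. Let $\zeta_k\xi_k=s_k$ be the equation of the $k$th node of the path in the total space. Choose the two coordinates on each inner component to be reciprocal. Then $\lambda$ is asymptotic to $s_1\cdots s_\ell$, times a nonzero factor given by the positions of the four points and the two end nodes. Near the $k$th node, $u$ and $v$ are unit multiples of $\zeta_k^w$ and $\xi_k^w$, in some order. Multiplying the $\ell$ equations $uv=t\varphi$ gives \eqref{formula} as the limit along the arc. Here $\Delta_k$ is the product of the two leading coefficients on the $k$th ruling. If $E$ meets this ruling at the affine coordinates $\beta,\beta'$, then $\Delta_k$ is a unit times $(\beta-\beta')^4$. The limit is finite and nonzero for every arc, so the function is a unit.

(2) Use three marked points of $H_1$ to extend the base coordinate of the ruling to the normalizations of the nearby curves. Its value at $b$ is a meromorphic function on $\tilde W$. Along an arc, it tends to the point where the path leaves $H_1$. For arcs centered at $o$ there are finitely many possibilities. By Zariski's main theorem the function is a morphism to $\PP^1$ at $o$. The same argument applies to $H_2$.
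\end{proof}

\section{A cluster of rational curves}

Fix $\delta\in\{0,1\}$ such that $m=g+1-\delta\geq5$, and put $n=2m-1$. Let $Z\subset\HH_0\times\check\PP^g$ be the locus where, for some numbering of the $p_j$, the divisor $D$ equals
\[
D_*=mp_1+\delta p_3
\]
and contains no fiber of $\pi_1$ or $\pi_2$. It is smooth and irreducible, of dimension $\dim\HH-2$. Its curves are $H_1\cup H_2$.

\begin{prop}\label{cluster}
We have $Z\subset W$. Near a point of $Z$, the map $W\to\HH$ has a set $\Omega$ of $n$ sheets, with the following properties.

(1) The local monodromy acts on $\Omega$ as $S_n$. The stabilizer of a sheet acts as $B_{m-1}$ on the branches of its nodes near $p_1$.

(2) The non-nodal curves with $t\neq0$ form hypersurfaces in $W$, whose closures meet $\{t=0\}$ exactly in $Z$. One of them is locally irreducible and consists of the curves with a cusp. The others consist of curves with a tacnode.

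(3) A small loop around the image of the cuspidal hypersurface acts on the curves of $\Omega$ as a cuspidal element. If $m$ is odd, a small loop around the image of one of the others acts as a swap on an odd number of curves of $\Omega$, and trivially on the rest of $\Omega$.
\end{prop}

\begin{proof}
\emph{Step 1: equations.} Both $H_i$ are smooth and tangent to $E$ at $p_1$. In suitable coordinates the nearby curves are therefore
\[
u+v+P(z)=0,\quad uv=tz\cdot(\text{unit}),\qquad P=z^m+c_1z^{m-1}+\dots+c_m.
\]
Eliminate $v$ and apply the Morse lemma. The curve becomes the double cover of the $z$-disc branched along
\[
F=P^2-4tzU,
\]
where $U$ is a unit depending on $z$ and the parameters. After rescaling $t$ we may assume that $U=1$ at $z=0$ along $Z$.

For $t\neq0$ the function $F$ is not a square, by the proof of Lemma \ref{balance}(2). So the $\delta$-invariant near $p_1$ is at most $m-1$. If $\delta=1$, the curve near $p_3$ has the form $uv=t(c+O(u,v))$. It has a node there exactly on a smooth hypersurface $c=O(t)$. Rational curves must have this node, so we restrict to that hypersurface. In both cases $W$ is then given, for $t\neq0$, by
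\begin{equation}\label{Qq}
F=(\text{unit})\cdot Q^2q,\qquad Q,q\text{ monic},\quad\deg Q=m-1,\quad\deg q=2.
\end{equation}
Choose coordinates $(t,y,b)$ on $\HH$ such that the image of $Z$ is $t=y=0$. By Abel's theorem, $(t,c_1,\dots,c_m,b)$ are coordinates on our space of curves. Moreover $y$ vanishes at $t=c_1=\dots=c_m=0$, and $\partial y/\partial c_1\neq0$.

\emph{Step 2: multiple roots.} Let $t\neq0$. A multiple root of $F$ is not a root of $zP$. Differentiating $F/(zU)$, we see that a root of multiplicity $k\geq2$ is a zero of order $k-1$ of
\[
M=2zUP'-(zU)'P.
\]
This function has $m$ zeros in the disc, so $\sum(k-1)\leq m$. Since $\sum\lfloor k/2\rfloor=m-1$, the curve has only nodes, apart from at most one cusp or tacnode.

Write $t=\epsilon^n$. We claim that $c_i=O(\epsilon^i)$ for the non-nodal curves, and for the curves with $y=O(\epsilon)$. Otherwise put $\eta=\max|c_i|^{1/i}$, and take a sequence of such curves with $\eta\to0$ and $\epsilon/\eta\to0$. After rescaling $z$ by $\eta$, we may assume $P\to P_\infty\neq z^m$. Then $F\to P_\infty^2$ and $M\to2zP_\infty'-P_\infty$. If $P_\infty$ has $j\geq1$ distinct nonzero roots, only $m-j$ zeros of $M$ approach roots of $P_\infty$. Hence $j=1$ and the curves are nodal. Also $P_\infty$ has a nonzero coefficient of $z^{m-1}$, so $y/\eta$ does not tend to zero. This is a contradiction in both cases.

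\emph{Step 3: the model.} Rescale $z$ by $\epsilon$ and $c_i$ by $\epsilon^i$. At $\epsilon=0$, equation \eqref{Qq} becomes
\[
P^2-4z=Q^2q.
\]
The differential of $P^2-Q^2q$ maps onto the polynomials of degree less than $2m$. Indeed, varying $Q$ and $q$ gives the multiples of $Q\gcd(Q,q)$. This polynomial is prime to $P$, and it has degree at most $m$ by the count in Step 2. So the solutions form a smooth curve $\Lambda$, and compact parts of $\Lambda$ deform smoothly with $(\epsilon,b)$.

The polynomial $q$ is not a square, so $\sqrt q$ defines a copy of $\CC^*$. On it, the functions $(P\pm Q\sqrt q)/2$ have product $z$. Each has a pole of order $m$ at one end and a zero of order $m-1$ at the other. So in a suitable coordinate $\zeta$, one of them is a multiple of $k(\zeta)=\zeta^m-\zeta^{m-1}$. The covering involution is $\zeta\mapsto\zeta'=\mu/\zeta$ for some $\mu\neq0$. We find
\[
z=a(\zeta+\zeta'-1-\mu),\qquad P=a^m\bigl(k(\zeta)+k(\zeta')\bigr),
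\]
\[
\Lambda=\{(a,\mu)\mid a^n\mu^{m-1}=-1\},\qquad c_1=a(m\mu+m-1).
\]
Thus $\Lambda$ is irreducible, and $c_1\colon\Lambda\to\CC$ is finite of degree $n$. It is ramified only at the $n$ points with $\mu=(m-1)^2/m^2$. The ramification is simple and the critical values are distinct. So its monodromy group is $S_n$.

The branches of the nodes are the solutions of $(k(\zeta)-k(\zeta'))/(\zeta-\zeta')=0$. In terms of $r=\zeta'/\zeta$, they form the fibers of
\[
\mu(r)=\frac{r(1-r^{m-1})^2}{(1-r^m)^2},
\]
with $r$ and $1/r$ belonging to the same node. This function has degree $2m-2$. It has $m-2$ double zeros and $m-1$ double poles. A cusp means $r=1$, which gives $\mu=(m-1)^2/m^2$; its local monodromy is a flip. A tacnode gives two simple critical points, and its local monodromy is a swap. By Riemann--Hurwitz there are $m-2$ tacnodal values of $\mu$.

Consider the normal subgroup generated by the swaps. Its orbits on the nodes are permuted transitively by the loop around $\mu=0$. This loop fixes the node $r\in\{0,\infty\}$, so there is only one orbit. Hence the monodromy group of $\mu(r)$ is $B_{m-1}$. This remains true over $\Lambda$, which is a cyclic cover of odd degree of the $\mu$-line.

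\emph{Step 4: cusps and tacnodes have different values of $c_1$.} Put $r=e^{2i\theta}$, so that $\mu=\sin^2((m-1)\theta)/\sin^2(m\theta)$. At a tacnode, $\sin\theta\neq0$ and $(m-1)\cot((m-1)\theta)=m\cot(m\theta)$. With $\xi=\cos^2\theta$, this gives
\[
\sin n\theta=n\sin\theta,\qquad n^2\xi\mu=(m\mu+m-1)^2.
\]
So $c_1^n=-(n^2\xi)^{m-1}(m\mu+m-1)$. The cusp corresponds to $\xi=1$. If the two values of $c_1^n$ agree, eliminating $\mu$ gives
\[
m\xi^n-n\xi^m+m-1=0.
\]
Let $v_2$ be a $2$-adic valuation. This equation gives $v_2(\xi)\geq-v_2(m)/(m-1)>-1$, so $v_2(\xi-1)>-1$. On the other hand,
\[
0=\frac{\sin n\theta}{n\sin\theta}-1=\sum_{j\geq1}\frac{(\xi-1)^j}{(2j+1)!}\prod_{i=1}^j\bigl(n^2-(2i-1)^2\bigr).
\]
Each factor of the product is divisible by $8$, and $v_2((2j+1)!/3!)\leq2j-2$. So the first term has strictly smaller valuation than all the others. This is a contradiction.

\emph{Step 5: conclusion.} Fix generic small $(\epsilon,b)$, and let $y/\epsilon$ run over a large disc. By Steps 2 and 3, the restriction of $W$ to this disc is a small deformation of $c_1\colon\Lambda\to\CC$, up to a constant factor. This gives (1).

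Each cuspidal or tacnodal point of $\Lambda$ deforms uniquely with $(\epsilon,b)$. By Step 2 these deformations give all the non-nodal curves. The $n$ cuspidal points are permuted transitively when $\epsilon$ is multiplied by the $n$th roots of unity. This gives (2).

Ramification can occur only at cuspidal curves, and by Step 4 the other curves in their fibers are nodal. There are $n(m-2)$ tacnodal points. If $m$ is odd, some fiber contains an odd number of them. This gives (3).
\end{proof}

\section{The curves outside the cluster}

Let $T\subset W$ be the Zariski closure of one of the hypersurfaces in Proposition \ref{cluster}(2). We have to show that the curves outside $\Omega$ stay nodal along $T$.

Fix $E$ without complex multiplication, and fix $L$. Let $A$ be a component of the variety of tuples $(f_1,f_2,p_1,\dots,p_{16})$ satisfying \eqref{rel} and $D_*\sim L$. It is isomorphic to $E^{16}$. The only linear relations among these classes which hold on all of $A$ are the multiples of
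\[
R=p_1+\dots+p_{16}+(g-3)(f_1+f_2)-4mp_1-4\delta p_3.
\]
An open subset $A^\circ$, containing all the good points, maps to $Z$. Fix a very general point $\alpha\in A$; it is good.

Let $Y$ be the normalization of a component of $T\times_\HH\tilde W$ which dominates $T$. We work over a neighborhood of $Z$ in $T$. A \emph{state} is a point of $Y$ over $\alpha$ whose second curve has divisor $D\neq D_*$.

Modulo $f_1$ and $f_2$, a point at distance $k$ from $p_j$ is equivalent to $(-1)^kp_j$. We call it even or odd according to $k$. Twice a point of a one-sided orbit is equivalent to zero. For a divisor of special points, let $n_j$ be the number of even points minus the number of odd points in the orbit of $p_j$. Consider the formal sum
\[
\Theta=mp_1+\delta p_3-\sum n_jp_j,
\]
and let $c=m-n_1$ be its coefficient of $p_1$. If the divisor has degree at most $g+1$, then $|c|\leq m+g+1$.

\begin{lemma}
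The divisor of a state has the form \eqref{D}.
\end{lemma}

\begin{proof}
Suppose that all points of $D$ are special. Then $\Theta$ is a multiple of $R$ modulo $f_1,f_2$. The coefficient of $p_2$ shows that it is an integral multiple. Since $|c|<4m-1$, we get $\Theta=0$. So $D$ consists of $m$ even points in the orbit of $p_1$ and $\delta$ in that of $p_3$. It contains no fiber, and $\Gamma=H_1\cup H_2$ has one node. By Lemma \ref{balance}(2), only the image $z$ of this node can differ from $p_1$ and $p_3$. So $D-D_*$ is a multiple of $z-p_1$ or of $z-p_3$. As $D\sim D_*$ and $f_1-f_2$ is not torsion, we get $D=D_*$.
\end{proof}

Each component of $\{t=0\}\subset Y$ is finite and surjective over the smooth variety $Z$. So each of its points over $A^\circ$ lies on a component of its pullback which dominates $A^\circ$. If this component contains a state, we call it a \emph{family of states}. Along it the divisor keeps the combinatorial type of \eqref{D}, and $x_1$ is determined up to $w$-torsion by $D\sim L$. Hence $x_1$ and the special points are morphisms to $E$ from a connected finite \'etale cover $\tilde A$ of $A$. By properness, the family attains every point of $\tilde A$ over $A^\circ$.

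Put $z_0=p_2$, $z_1=\iota_1z_0$, $z_2=\iota_2z_1$, and so on. A \emph{row} is a divisor $z_0+\dots+z_{k-1}$ with $k\geq0$. We will move $x_1$ to a special point $z$ in three situations.
\begin{itemize}
\item[(I)] $\ell\geq3$. We take for $z$ a fixed point of $\iota_2$.
\item[(II)] $\ell=1$, the divisor $D'$ meets an orbit $O$, and either $w=1$ or $p_2\in O$. Among the points of $O$ of largest multiplicity in $D'$, we take one farthest from the center.
\item[(III)] $\ell=1$, $w\geq2$, and the part of $D'$ in the orbit of $p_2$ is a row of $k$ points. We take $z=z_k$.
\end{itemize}

\begin{lemma}\label{wall}
In each situation, the family has a point $o$ over a good point at which $x_1=z$. The divisor at $o$ is not $D_*$.
\end{lemma}

\begin{proof}
Form $\Theta$ and $c$ for the divisor $wz+D'$. Then $w(x_1-z)\equiv\Theta$ modulo $f_1,f_2$, with rational coefficients. Consider the divisor obtained from \eqref{D} by setting $x_1=z$. Let $n^-$ be the number of its odd points in the orbit of $p_1$, and let $n^0$ be the number of its points outside this orbit. Then
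\[
c=2n^-+n^0-\delta.
\]
Suppose that $c\leq2$. Then $n^-\leq1$, so a neighbor of $p_1$ is missing from $D'$. By Lemma \ref{shape}, the part of $D'$ in this orbit is empty or a reduced interval containing $p_1$. If $w=1$, this gives $n_1\leq2$, and then $c\geq m-2\geq3$. Hence $c\geq3$ whenever $w=1$. If $w\geq2$, then $n^0\geq w\ell$. So $c>0$ in all cases, which gives the last assertion.

Suppose that $\{x_1=z\}\subset\tilde A$ has no good point. If it is nonempty, its components are parallel divisors, and each lies in one of the countably many divisors of non-good points. There are two possibilities. The first is that $x_1-z$ is constant or proportional to $f_1-f_2$; we then put $\varrho=0$. The second is that a class $\varrho\in\{2p_j,\,p_i\pm p_j\}$, corrected by an element of $\ZZ f_1+\ZZ f_2$, vanishes on a component. This class is determined up to sign by the direction of the component, so it vanishes on all of them. It is then an integral multiple of $x_1-z$. In both cases
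\[
e\Theta\equiv w\varrho+\beta R\pmod{f_1,f_2}
\]
as formal sums, for some integer $e\neq0$.

At least twelve $p_j$ with $j\neq1,3$ do not occur in $\varrho$, and for these $\beta=-en_j$. If $\beta\neq0$, then $\deg D'\geq11$ and $w\leq g-10$. The coefficient of $p_1$ now gives $4m-1-|c|\leq2w$, which is false. So $\beta=0$. Since $c>0$, we conclude that
\begin{equation}\label{bad}
\Theta=cp_1\ \text{ with }c\mid2w,\qquad\text{or}\qquad\Theta=c(p_1\pm p_j)\ \text{ with }c\mid w.
\end{equation}

This is impossible if $w=1$. It is impossible in (I) with $w\geq2$, where $c\geq3w-1$. In the remaining cases $z$ lies in the orbit of $p_2$. Let $d$ be the degree of $D'$ in that orbit. In (III) we have $n_2\in\{w,1-w\}$, so $n_2\neq0$. In (II), $n_2=0$ would force $d\geq w+2$, because $z$ lies in $D'$; then $c>2w$.

So $n_2\neq0$, and \eqref{bad} gives $j=2$ and $n_3=\delta$. Then $w\geq c\geq2n^-+w+d$. Thus we are in (III) with $z=p_2$, and $D'$ is $\delta p_3$ or $p_1+\delta p_3$. In this case $x_1-p_1$ is a torsion point, which is nonzero because $x_1$ is not special. A very general point of $\{p_2=x_1\}$ is then good, a contradiction.
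\end{proof}

\begin{lemma}\label{moves}
In each situation, $Y$ has another state whose special part agrees with $D'$ outside the orbit of $z$. In (I) and (II) it has smaller length. In (II) with $O$ two-sided it has $\ell=1$. In (III) it has $\ell=1$, and its row is longer by one point.
\end{lemma}

\begin{proof}
We follow \eqref{formula} along the family as we approach $o$. If the limit of $H_i\cdot E$ contains no fiber of $\pi_i$, then $H_i$ stays smooth and $\kappa_i$ is bounded.

In (I), the points $x_1$ and $x_2$ both tend to the center $z$, and the rest of the chain runs outwards. So $\iota_1$ moves the limit of $x_1$ outwards, and $\iota_2$ does the same for $x_\ell$. By Lemma \ref{shape}, neither limit of $H_i\cdot E$ contains a fiber. We have $\Delta_1\to0$, and no $\varphi(x_k)$ tends to zero. Hence $\lambda^w/t^\ell\to\infty$.

In (II), no fiber appears, because $z$ has maximal multiplicity. If $\iota_iz=z$, we use here that $w=1$ and that $z\notin H_i$. Some neighbor $\iota_iz$ has smaller multiplicity than $z$. So $z\in H_i$, and $\kappa_i=O(x_1-z)$. If $z=p_j$, this holds for both $i$, while $\varphi$ has a simple zero. Again $\lambda^w/t\to\infty$.

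In both cases $\lambda^w/t^\ell$ has a polar divisor through $o$, since $Y$ is normal. It lies in $\{t=0\}$, since $\lambda$ is holomorphic. By Lemma \ref{cross}(1), it contains a family of states through $o$ of smaller length.

In (III) we claim that $\lambda^w/t\to0$. If $k=0$, then $\varphi(x_1)\to0$ and both $\kappa_i$ have nonzero limits. If $k\geq1$, write $z_{k-1}=\iota_iz$. Then $H_i$ degenerates to the union of a section and a ruling. Both pass through $z$, because $w\geq2$. So the derivative of the equation of $H_i$ at $x_1$ tends to zero, and $\kappa_i\to\infty$. The other coefficient has a nonzero limit. This proves the claim.

Thus $\lambda^w/t$ has a zero divisor through $o$. Suppose that it does not lie in $\{t=0\}$. Then its curves are reducible, with $a$ and $b$ on different components. The limit of each of these components contains exactly one of the two sections at $o$. For $k=0$ this contradicts Lemma \ref{balance}(2). For $k\geq1$, the limit containing the section of $R_i$ has contacts at $z$ on one side only, contradicting Lemma \ref{balance}(1). So we obtain a family of states through $o$ of greater length.

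It remains to identify the new state. It has the same divisor at $o$ as the old one. By Lemma \ref{cross}(2), its chain $x_1',\dots,x'_{\ell'}$ tends to the orbit of $z$. So nothing changes in the other orbits. Suppose that $\ell=1$ and that the orbit is two-sided. Then $x_1'$ tends to $z$ or $\iota_1z$, and $x'_{\ell'}$ tends to $z$ or $\iota_2z$. Since $x_2'=\iota_2x_1'$ and $\ell'$ is odd, this forces $\ell'=1$ and $x_1'\to z$. The new special part is $D'+(w-w')z$. In (III) we have $w'<w$, and Lemma \ref{shape} gives $w-w'=1$.
\end{proof}

\begin{prop}\label{outside}
At a generic point of $T$ near $\alpha$, all the curves outside $\Omega$ are integral and nodal. If $T$ is the cuspidal hypersurface, the monodromy over $T$ moves any of them to any other.
\end{prop}

\begin{proof}
Such a curve lies on a component $Y$ which has a state. There are only finitely many possible lengths. So we can apply (I) until $\ell=1$, and then (II) until $D'$ misses the orbit of $p_2$.

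Now repeat the following. Apply (III) until $w=1$. If $D'$ is not a row, apply (II) in another orbit, and then (I) until $\ell=1$. The row is unchanged by these last steps, and the length has dropped below $1$, so $w\geq2$ again. Each round makes the row longer. We therefore end with the state
\[
D=x+z_0+\dots+z_{g-1},
\]
which does not depend on $Y$.

The curve $C$ of this state is nodal. It consists of $H_1$, $H_2$ and $g-1$ rulings. Its $g$ nodes on $E$ other than $p_2$ are smoothed when $t\neq0$, and they join the components into a tree. So the nearby curves of $W$ with $t\neq0$ keep the other $g$ nodes. They are integral and nodal, which proves the first assertion.

Keeping one of these nodes is a hypersurface in $\HH\times\check\PP^g$; for $p_2$, see Step 1 of Proposition \ref{cluster}. Its differential along $\check\PP^g$ is evaluation of $H^0(\omega_C)$ at the node. These $g$ evaluations are independent, since normalizing the $g$ nodes leaves $C$ connected. So $W\to\HH$ is a local isomorphism at $C$. If $T$ is locally irreducible, only one component of $T\times_\HH W$ passes through this point. Hence only one component has a state.
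\end{proof}

\noindent{\bf Proof of Theorem \ref{main} for $g\geq4$.} By Proposition \ref{outside}, the loops of Proposition \ref{cluster}(3) act trivially on all branches outside $\Omega$. Choose $\delta$ so that $m$ is odd; then $m\geq5$. We obtain a tacnodal element of $G_g$. From now on take $\delta=0$. We obtain a cuspidal element, exchanging two curves $C_1,C_2\in\Omega$. By Proposition \ref{cluster}(1), the stabilizer of $C_1$ maps onto $B_g$.

We show that $G_g$ is doubly transitive on the curves. A loop in $T$ can be pushed to a nearby loop in $U_g$, which preserves $\{C_1,C_2\}$. Correcting by the cuspidal element, we may assume that it fixes $C_1$. By Proposition \ref{outside}, all pairs $(C_1,C)$ with $C\notin\Omega$ lie in one orbit. By Proposition \ref{cluster}(1), all pairs of distinct curves of $\Omega$ lie in one orbit $\mathcal P$. It is enough to find a pair in $\mathcal P$ with first curve in $\Omega$ and second curve outside.

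By Lemma \ref{shape}, a component of $\{t=0\}\subset W$ through $Z$ has generic divisor $(g+1)x$ or $gx'+p_1$. Apply the arguments for (III) and (II) on $\tilde W$ itself, with $z=p_1$. They show that if one of these two types occurs, so does the other. So the closure of $\mathcal P$ contains pairs
\[
\bigl((g+1)x,\ gx'+p\bigr),\qquad p\in\{p_1,\dots,p_{16}\},
\]
over an open subset of $\HH_0$. The variety of all such pairs is irreducible: given $E$, $L$ and $x$, the point $x'$ is arbitrary and determines $p$. Hence the closure of $\mathcal P$ contains all of them. In particular it contains $((g+1)p_1,\,gx'+p_2)$ over $\alpha$. A nearby pair is as required.

So $G_g$ is doubly transitive on the curves and induces a transposition. It therefore maps onto $S_{N_g}$. Lemma \ref{group} and Proposition \ref{sign} finish the proof. $\square$

\section{Curves of positive genus on a fixed surface}

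Let $X$ be generic, $1\leq h<g$ and $d=g-h$. Let $V\subset|L|$ be the closure of the locus of curves of geometric genus $h$. By \cite{Ch19}, every component of $V$ has dimension $h$, has nodal generic member, and contains a rational curve.

Near a rational curve $C_0$, the smoothing parameters $s_1,\dots,s_g$ of its nodes are coordinates on $|L|$. They correspond to a basis $\eta_1,\dots,\eta_g$ of $H^0(\omega_{C_0})$, where $\eta_i$ has poles only at the $i$th node. The local components of $V$ are the coordinate subspaces $\CC^I$ with $|I|=h$.

\begin{lemma}\label{severi}
The variety $V$ is irreducible, and the monodromy over $V$ acts on the branches as $B_d$. It contains curves with one cusp and $d-1$ nodes. If $d\geq2$, it contains curves with one tacnode and $d-2$ nodes. These curves can be chosen so that $|L|$ deforms their singularities versally.
\end{lemma}

\begin{proof}
We have found a smooth surface with a rational curve $C$ which has one cusp and $g-1$ nodes, and which is a limit of two rational curves $C_0,C_1$. Consider the map from $|L|$ to the versal deformations of the cusp and of $g-2$ nodes. An element of the kernel of its differential is a form on $\PP^1$ with at most two simple poles and a zero at the cusp, so it vanishes. Hence the map is a local isomorphism, also on the nearby surfaces.

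On a nearby generic surface, the curves which stay singular near these $g-1$ points therefore form an irreducible curve. It contains $C_0$, $C_1$ and a cuspidal curve. The latter has genus one, since the rational curves are nodal. Smoothing $h-1$ nodes gives the required cuspidal curves. It also gives a component of $V$ containing both $C_0$ and $C_1$.

By Theorem \ref{main}, the subgroup of $G_g$ acting trivially on $C_1$ is transitive on the other curves with labeled branches. It preserves our component, which therefore contains every $\CC^I$ at $C_0$ and at all the curves other than $C_1$. Exchanging $C_0$ and $C_1$, we see that $V$ is irreducible. The same argument shows that the cover of $V$ given by labeling the branches is irreducible. The tacnodal curves exist by \cite[Theorem 1.1]{GK14}, which gives a curve with one tacnode and $g-3$ nodes at which $|L|$ is versal.
\end{proof}

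\begin{lemma}\label{meet}
The monodromy group $K$ over $V\times V$ of the $2g-2$ intersection points of two curves is $h$-transitive.
\end{lemma}

\begin{proof}
We count intersections on the normalizations. Let $h=1$, and take $C'$ close to $C$. Near each node, each branch of $C$ meets the opposite branch of $C'$. This accounts for all $2g-2$ points, so $K$ is transitive by Lemma \ref{severi}.

Let $h\geq2$. The group $K$ is normal in the group $\hat K$ obtained by also varying $X$. Take generic $s\in\CC^I$ and $s'\in\CC^{I'}$, and put $j=|I\cup I'|$. Any $j$ with $h\leq j\leq\min(2h,g)$ is possible. As $\epsilon\to0$, the intersection of the curves $\epsilon s$ and $\epsilon s'$ tends to the zero scheme of $\sum(s_i-s_i')\eta_i$ on $C_0$. So it consists of $2j-2$ moving points and of $2g-2j$ points labeled by the branches of the other nodes. By varying $s,s'$ and using Theorem \ref{main}, we get a subgroup $K_j\subset\hat K$ with these two sets as its orbits.

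Suppose that $j\geq3$. Then the $j$ forms $\eta_i$ map $\PP^1$ birationally onto its image. Otherwise the $j$ pairs of points would belong to one involution. By Theorem \ref{main} the same would hold for any three pairs, and hence for all $g$ pairs. This is impossible, since $\omega_{C_0}$ is very ample. By the uniform position theorem, $K$ contains the symmetric group of the $2j-2$ moving points.

If $2h\geq g$, take $j=g$, and we are done. Otherwise $j$ takes at least three values. The pairs $\{2j-2,2g-2j\}$ are then not all equal, so $\hat K$ is transitive. Call two points equivalent if their transposition lies in $K$. The classes are blocks for $\hat K$, so they have equal size. For $j=2h-1$ and for $j=2h$, the class containing the moving points is stable under $K_j$. So its size is $2j-2$ or $2g-2$. Hence there is one class, and $K=S_{2g-2}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{positive}.} Let $\mathcal I$ be the normalization of the variety of tuples $(C,q_1,\dots,q_h)$ with $C\in V$ and $q_i\in C$. It is irreducible and generically finite over $X^h$. By Lemma \ref{severi}, the stabilizer of a curve maps onto $B_d$.

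Consider a component of $\mathcal I\times_{X^h}\mathcal I$, other than the diagonal, which dominates $X^h$. It is generically finite over $V\times V$, so it dominates $V\times V$. By Lemma \ref{meet} there is only one such component. So the action on the curves is doubly transitive.

Let $V'\subset V$ be an irreducible divisor of cuspidal or tacnodal curves as in Lemma \ref{severi}. Take a generic $C\in V'$ and generic points $q_i\in C$. These points impose independent conditions on the holomorphic forms of the normalization. By versality, $\mathcal I$ is smooth at this tuple. The map to $X^h$ is \'etale there in the tacnodal case, and simply ramified along $V'$ in the cuspidal case. The images of these tuples fill a divisor $\Delta\subset X^h$.

Let $C'\neq C$ be another curve of $V$ through the $q_i$. The pair $(C,C')$ moves in dimension $2h-1$, so it is generic in $V'\times V$. Thus $C'$ is nodal. It is also transverse to $C$, because the holomorphic forms on its normalization have no common zero. Suppose that $\mathcal I\to X^h$ were ramified at $C'$. Then the image of the differential would be the tangent space of $\Delta$. This space would contain both $\bigoplus T_{q_i}C'$ and $\bigoplus T_{q_i}C$, which together span the tangent space of $X^h$. This is impossible.

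So a small loop around $\Delta$ acts trivially on all other curves and their branches. We obtain a cuspidal element, and a tacnodal element if $d\geq2$. By double transitivity the group maps onto $S_{N_{g,h}}$, and Lemma \ref{group} applies. $\square$

\end{document}
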